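\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}

\title[The asymptotic Plateau problem without mean-convexity]{Hypersurfaces of constant higher order mean curvature in hyperbolic space with arbitrary asymptotic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the asymptotic Plateau problem for the $k$-th mean curvature in $\bH^{n+1}$ with no geometric assumption on the boundary, provided $n-k\le 4$. For every $\sigma\in(0,1)$, every closed smooth embedded hypersurface of the sphere at infinity bounds a smooth, complete, embedded, admissible hypersurface with $H_k^{1/k}=\sigma$. We also show that a bound on $n-k$ is necessary: when $n-k\ge 11$ and $\sigma$ is small, there is a real analytic domain at infinity which no admissible solution spans. The existence proof rests on a curvature estimate for stable hypersurfaces that need not be graphs.
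\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $n\ge3$. For $\kappa\in\bR^n$, let $\sigma_k(\kappa)$ be the $k$-th elementary symmetric polynomial, let $H_k=\binom nk^{-1}\sigma_k$, and let
\[\Gamma_k=\{\kappa:\sigma_j(\kappa)>0\ \text{ for } 1\le j\le k\}\]
be the G\r{a}rding cone. Suppose we are given a closed, embedded, smooth hypersurface $\Lambda$ of the ideal boundary $\partial_\infty\bH^{n+1}$ and a number $\sigma\in(0,1)$. The asymptotic Plateau problem asks for a smooth complete hypersurface $\Sigma\subset\bH^{n+1}$ whose principal curvatures satisfy
\begin{equation}\label{eq}
H_k^{1/k}(\kappa[\Sigma])=\sigma,\qquad \kappa[\Sigma]\in\Gamma_k,
\end{equation}
and for which $\partial_\infty\Sigma=\Lambda$.

For the two extreme values of $k$, the problem has been solved for arbitrary $\Lambda$. When $k=1$, Anderson \cite{An} (for $\sigma=0$) and Tonegawa \cite{To} used geometric measure theory to find solutions, which are smooth if $n\le6$. When $k=n$, the solutions are locally convex, and they were found by Labourie \cite{La} and Rosenberg--Spruck \cite{RS}; see Guan--Spruck--Xiao \cite{GSX} for the general locally convex theory.

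For $2\le k\le n-1$, neither method applies. Guan and Spruck \cite{GS} assumed that $\Lambda$ bounds a \emph{mean-convex} domain in $\bR^n$ and obtained vertical graphs when $\sigma$ exceeds a constant close to $0.37$. The restriction on $\sigma$ was lifted by Lu \cite{Lu} for $k=n-1$, by Wang \cite{W1} for $k=2$, and finally for all $k$ by Mei--Yan \cite{MY}. Wang \cite{W2} independently treated a large range of $k$, and covered the remaining indices in an appendix using an observation from \cite{MY}. Shi--Sui \cite{SS} proved the analogous theorem for $p$-convex hypersurfaces. All of these results assume mean-convexity. It gives a lower bound for the vertical component of the normal, and their curvature estimates are built on that bound. Sui and Sun \cite{SuS} instead assumed the existence of an asymptotic subsolution. To our knowledge, the problem for general $\Lambda$ has been open for every pair $(n,k)$ with $2\le k\le n-1$.

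In this paper we remove all geometric assumptions on $\Lambda$ when $n-k\le4$, and we show that this cannot be done when $n-k$ is large. We call an open set \emph{smooth} if its boundary is a smooth embedded hypersurface and the set lies locally on one side of it. Every $\Lambda$ as above, connected or not, is the boundary of a smooth open set $\Omega\subset\partial_\infty\bH^{n+1}$.

\begin{definition}\label{span}
A properly embedded hypersurface $\Sigma$ \emph{spans} $\Omega$ if $\Sigma=\partial D$ for an open set $D\subset\bH^{n+1}$ which lies locally on one side of $\Sigma$, contains a neighborhood of each point of $\Omega$, and misses a neighborhood of each point of $\partial_\infty\bH^{n+1}\setminus\overline\Omega$. Principal curvatures are taken with respect to the unit normal $\nu$ pointing out of $D$, the shape operator being $A=-\overline\nabla\nu$.
\end{definition}

Such a hypersurface is complete and satisfies $\partial_\infty\Sigma=\partial\Omega$. It may be disconnected. The vertical graphs of \cite{GS}, with their upward normals, are examples.

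\begin{theorem}\label{main}
Let $2\le k\le n-1$ and $n-k\le4$. Let $\Omega\subset\partial_\infty\bH^{n+1}$ be any smooth open set with nonempty boundary $\Lambda$, and let $\sigma\in(0,1)$. Then there is a smooth hypersurface $\Sigma$ which spans $\Omega$ and satisfies \eqref{eq}. Its closure is a $C^1$ hypersurface with boundary $\Lambda$, and its principal curvatures tend to $\sigma$ at infinity. The same statement holds with $H_k/H_{k-1}$ in place of $H_k^{1/k}$.
\end{theorem}

Together with the cases $k=1$ and $k=n$, this settles the problem for all $k$ and all $\Lambda$ when $n\le6$. In particular, if $3\le n\le6$, every $\Lambda$ bounds a complete embedded hypersurface with any prescribed constant scalar curvature in $(-n(n-1),0)$.

\begin{theorem}\label{counter}
Let $k\ge2$ and $n-k\ge11$. For every sufficiently small $\sigma>0$, there is a domain $\Omega\subset\partial_\infty\bH^{n+1}$, bounded by a product of round spheres $S^{n-2}\times S^1$, such that no $C^2$ hypersurface spanning $\Omega$ satisfies \eqref{eq}.
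\end{theorem}

\begin{remark}
We leave the range $5\le n-k\le10$ open. The number $11$ comes from an explicit barrier and has not been optimized. The case $k=1$ suggests that the transition lies between $n-k=5$ and $n-k=6$. Note also that Theorem \ref{counter} concerns the orientation determined by $\Omega$.
\end{remark}

Without mean-convexity, we can neither assume that $\Sigma$ is a graph nor prescribe its topology. We therefore replace the gradient bound by stability, and the maximum principle by integral estimates of Schoen--Simon--Yau type \cite{SSY}. As in Bellettini \cite{Be}, see also \cite{HLW}, these estimates are truncated at high levels of the curvature. The obstacle is that the linearized operator is not uniformly elliptic, so the usual Sobolev inequality loses too many powers of the curvature. Our main new tool, Lemma \ref{iso}, avoids this loss. The unfavorable term in the Simons inequality is essentially $-\sigma_{k+1}$, which is a sum of Jacobians of the position and the normal. The isoperimetric inequality, applied to the degrees of these maps, bounds it by exactly the degenerate Dirichlet energy that stability controls.

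To produce stable solutions, we solve an equation for graphs in $\bH^{n+1}\times\bR$ and let the graphs blow up to a cylinder. For mean curvature type equations this idea is due to Schoen--Yau \cite{SY}, Andersson--Metzger \cite{AM} and Eichmair \cite{Ei}. It requires local estimates, which fail for $\sigma_k$ equations in general \cite{Ur}. So we first apply it to the operator $\sigma_k-a\sigma_{k-1}$ with $a>0$, of the kind studied in \cite{GZ}. We then let $a\to0$ by means of a global estimate.

Section \ref{prelim} contains the algebra, including a short proof of a concavity inequality of the type proved by Ren--Wang \cite{RW} and Yan \cite{Yan}. In Section \ref{est} we derive the curvature estimates. Theorem \ref{main} is proved in Section \ref{exist}, and Theorem \ref{counter} in Section \ref{nonexist}.

\section{Preliminaries}\label{prelim}

We work in $\bR^N$, where $N=n$ or $N=n+1$. The constants $c,C>0$ in this section depend only on $n,k,\sigma$.

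\subsection{Properties of the $\sigma_k$ operator}

Write $q_k=\sigma_k/\sigma_{k-1}$ and $\one=(1,\dots,1)$, and let $(\lambda|i)$ denote $\lambda$ with its $i$-th entry deleted. We use the following standard facts, along with the Newton--Maclaurin inequalities. The cone $\Gamma_k$ is convex, it is a component of $\{\sigma_k>0\}$, and $\sigma_k^{1/k}$ is concave on it. If $\lambda\in\Gamma_k$, then $(\lambda|i)\in\Gamma_{k-1}$. If moreover $\lambda_1\ge\dots\ge\lambda_N$, then
\begin{equation}\label{cone}
\lambda_k>0,\qquad |\lambda_i|\le C\lambda_k\ \text{ for } i\ge k,\qquad \lambda_1-\lambda_N\le\frac Nk\lambda_1 .
\end{equation}

The next lemma restates the recursion of Marcus and Lopes \cite{ML}; compare \cite{Br}.

\begin{lemma}\label{rep}
For any integers $1\le k\le N$, there are a finite dimensional vector space, a linear functional $\ell\neq0$ on it, and nonnegative quadratic forms $Q_1,\dots,Q_N$ such that, with $Q_x=\sum x_iQ_i$,
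\[q_k(x)v^2=\min\{Q_x(y):\ell(y)=v\}\qquad\text{for all }x\in\Gamma_{k-1},\ v\in\bR .\]
In particular, $q_k$ is concave and nondecreasing on $\Gamma_{k-1}$.
\end{lemma}

\begin{proof}
For $k=1$, where $\Gamma_0=\bR^N$, take $\ell(y)=y$ and $Q_i(y)=y^2$ on $\bR$. For $k\ge2$, put $r_i=q_{k-1}(x|i)$. Then $x_i+r_i=\sigma_{k-1}(x)/\sigma_{k-2}(x|i)>0$, and Euler's identity gives
\[kq_k(x)v^2=\sum_i\frac{x_ir_i}{x_i+r_i}v^2=\sum_i\min_{s\in\bR}\big[x_i(v-s)^2+r_is^2\big].\]
Now represent each $r_is^2$ by induction.
\end{proof}

\subsection{The approximate equations}

Let $\bar a=(n-k+1)\sigma/k$. For $0\le a\le\bar a$, define
\[F=\sigma_k-a\sigma_{k-1},\qquad b=\binom nk\sigma^k-a\binom n{k-1}\sigma^{k-1}\ge0,\qquad \cS=\{\lambda\in\Gamma_k:F(\lambda)=b\}.\]
When $N=n$, we have $\sigma\one\in\cS$ for every $a$. The condition $\kappa\in\cS$ is then \eqref{eq} if $a=0$, and it is $H_k/H_{k-1}=\sigma$ if $a=\bar a$. The set
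\[\mathcal C=\{\lambda\in\Gamma_k:q_k-b/\sigma_{k-1}\ge a\}\]
is convex, and $\sigma_k\ge\max(b,ca^k)\ge c$ on it. Hence it is closed in $\bR^N$.

We write $F_i,F_{ij}$ for the partial derivatives of $F$. For $\lambda_1\ge\dots\ge\lambda_N$, put
\[\cF=\sum F_i,\qquad P=\sum F_i\lambda_i^2,\qquad \Pi=\lambda_1\cdots\lambda_{k-1},\qquad m_i=\max(\lambda_i,\lambda_k).\]

\begin{lemma}\label{alg}
On $\cS$ we have
\begin{gather}
F_i\ge c\,\Pi\lambda_k^2/m_i^2,\qquad c\,\Pi\le\cF\le C\sigma_{k-1}\le C'\Pi,\qquad P\ge c\,\Pi\lambda_k^2,\label{a1}\\
\cF\ge c\lambda_1^{1/(k-1)}\ge c',\qquad ca\le\lambda_k\le C\cF,\qquad F_i\ge c\lambda_1^{-k-1},\label{a2}\\
\sum F_i\lambda_i=kb+a\sigma_{k-1},\qquad P\le(k-1)b\lambda_1-(k+1)\sigma_{k+1}+C\cF.\label{a3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Delta_j=\sigma_j^2-\sigma_{j-1}\sigma_{j+1}$, with $\Delta_0=1$. For any real vector $x$,
\[\Delta_{j-1}(x|i)=\sigma_{j-1}\partial_i\sigma_j-\sigma_j\partial_i\sigma_{j-1},\qquad \sum x_i^2\partial_i\sigma_j=\sigma_1\sigma_j-(j+1)\sigma_{j+1}.\]
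Therefore $\sum x_i^2\Delta_{j-1}(x|i)=(j+1)\Delta_j-\sigma_j^2$, and induction gives
\[(j+1)\Delta_j(x)\ge\sigma_j(x_1^2,x_2^2,\dots).\]
Since $a\le q_k$ on $\cS$, it follows that
\[F_i\ge\sigma_{k-1}(\lambda|i)-q_k\sigma_{k-2}(\lambda|i)=\frac{\Delta_{k-1}(\lambda|i)}{\sigma_{k-1}}\ge\frac{(\Pi\lambda_k/m_i)^2}{k\sigma_{k-1}}.\]
By \eqref{cone}, $\sigma_{k-1}\le C\Pi$. This proves the first inequality in \eqref{a1}. The others follow by taking $i=k$ and from $F_i\le\sigma_{k-1}(\lambda|i)$.

Next, $c\le\sigma_k\le C\Pi\lambda_k$. So $\lambda_1\ge c$ and $\Pi^{k-1}\ge\lambda_1(\Pi\lambda_k)^{k-2}\ge c\lambda_1$. Also $a\le q_k\le C\lambda_k$, $\lambda_k^{k-1}\le\Pi$, and $F_i\ge c/(\Pi\lambda_1^2)$. These give \eqref{a2}.

The identity in \eqref{a3} is Euler's. Finally, $P=b\sigma_1+ka\sigma_k-(k+1)\sigma_{k+1}$, where $\sigma_1\le(k-1)\lambda_1+C\lambda_k$ and $\sigma_k=b+a\sigma_{k-1}\le C\cF$.
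\end{proof}

Thus $\cS=\partial\mathcal C$ is smooth, and we may define $\Theta:\bR^N\to\bR$ by
\[\kappa-\Theta(\kappa)\one\in\cS .\]
The function $\Theta$ is symmetric, concave, and smooth in $(\kappa,a)$. Its derivatives are $\Theta_i=F_i/\cF>0$, evaluated at $\kappa-\Theta\one$. It is also smooth, concave and elliptic as a function of symmetric matrices. Since $-1\le\Theta(0)\le0$,
\begin{equation}\label{Theta}
|\Theta(\kappa)|\le1+\max|\kappa_i|,\qquad \Theta(\kappa)\le\sigma_1(\kappa)/N .
\end{equation}
A vector $\kappa\in\bR^n$ lies in $\cS$ if and only if $(\kappa,0)\in\bR^{n+1}$ does.

At a diagonal matrix, the second derivative of $F$ in a symmetric direction $X$ is
\begin{equation}\label{second}
\sum_{i\ne j}F_{ij}(X_{ii}X_{jj}-X_{ij}^2),\qquad\text{and}\qquad (\lambda_i-\lambda_j)F_{ij}=F_j-F_i .
\end{equation}
On $\cS$, concavity of $\Theta$ makes this form nonpositive in tangential directions. In particular $F_{ij}\ge0$.

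\subsection{A concavity inequality}

\begin{lemma}\label{conc}
Let $\lambda\in\cS$ be ordered, let $L>\lambda_1$, and suppose $\sum F_i\xi_i=0$. Then
\[-\sum F_{ij}\xi_i\xi_j+2\sum_{i>1}\frac{F_i\xi_i^2}{L-\lambda_i}\ge\frac{2k\,F_1\xi_1^2}{(N+k-2)L+C}.\]
\end{lemma}

\begin{proof}
Put $x=(\lambda_2,\dots,\lambda_N,-a)$, with entries indexed by $2,\dots,N+1$. On the segment from $(\lambda_2,\dots,\lambda_N,0)$ to $x$ we have $\sigma_{k-1}\ge\sigma_{k-1}(x)=F_1>0$, so $x\in\Gamma_{k-1}$. Since $F=\lambda_1\sigma_{k-1}(x)+\sigma_k(x)$, the set $\cS$ is locally the graph
\[\lambda_1=g:=\beta-q,\qquad \beta=b/\sigma_{k-1}(x),\quad q=q_k(x).\]
We have $q\le C$: if $q>0$, then $x\in\Gamma_k$ and $cq^k\le\sigma_k(x)\le b$. Let primes denote derivatives in the direction $\bar\xi=(\xi_2,\dots,\xi_N,0)$. Then
\[g'=\xi_1,\qquad F_1g''=-\sum F_{ij}\xi_i\xi_j,\qquad F_i=-F_1\partial_ig\ge F_1\partial_iq .\]

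Let $y$ and $y^0$ be minimizers in Lemma \ref{rep}, with $v=1$, at $x$ and at $(1,\dots,1,0)$ respectively. Then $Q_i(y)=\partial_iq$ and $\sum_{i=2}^NQ_i(y^0)=(N-k)/k$. The vector $z=y^0-y$ satisfies $\ell(z)=0$, so $Q_x(y,z)=0$ and $Q_x(z)=Q_x(y^0)-q$. For any $s\in\bR$ we have $q_k(x+t\bar\xi)\le Q_{x+t\bar\xi}(y+tsz)$, with equality at $t=0$. Comparing second order terms and applying the Cauchy--Schwarz inequality to each $Q_i$, we get
\begin{align*}
\tfrac12q''&\le2sQ_{\bar\xi}(y,y^0)-2sq'+s^2\big(Q_x(y^0)-q\big)\\
&\le\sum_{i=2}^N\frac{\partial_iq\;\xi_i^2}{L-\lambda_i}-2sq'+s^2\Big(\frac{N-k}kL-q\Big).
\end{align*}
Concavity of $\sigma_{k-1}^{1/(k-1)}$ gives $\beta\beta''\ge\frac k{k-1}(\beta')^2$, and so $\frac12\beta''\ge-2s\beta'-\frac{2(k-1)}ks^2\beta$. Using $\beta=\lambda_1+q$, we conclude that
\[\tfrac12g''+\sum_{i=2}^N\frac{\partial_iq\;\xi_i^2}{L-\lambda_i}\ge-2s\xi_1-s^2\,\frac{(N+k-2)L+C}k .\]
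Maximize in $s$ and multiply by $2F_1$.
\end{proof}

\section{The curvature estimates for stable hypersurfaces}\label{est}

In this section and the next, we assume $n-k\le4$ and $0<a\le\bar a$. Since $k\ge2$ and $N\le k+5$,
\begin{equation}\label{47}
\frac{2k}N\ge\frac{2k}{N+k-2}\ge\frac47>\frac9{16}.
\end{equation}
We fix $\gamma\in(\frac9{16},\frac47)$ and $p\in(\frac72,2+2\sqrt\gamma)$. Then
\begin{equation}\label{p}
p^2/4<p-1+\gamma,\qquad 0<8-2p<1 .
\end{equation}

\subsection{The setting}

Let $M^N$ be a smooth oriented hypersurface, properly embedded in a bounded open set $U$. We assume that the eigenvalues $\lambda$ of $h=A-\psi I$ lie in $\cS$, in one of two cases.
\begin{itemize}
\item[(I)] $U\subset\bH^{n+1}$, $N=n$, and $\psi=0$.
\item[(II)] $U\subset\bH^{n+1}\times\bR$, $N=n+1$, and $\psi=\delta t+\text{const}$. Here $t$ is the coordinate on $\bR$, $0<\delta\le1$, and $|\psi|\le c_1a$ on $M$, for a small $c_1(n,k,\sigma)>0$.
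\end{itemize}
Let $F^{ij}=\partial F/\partial h_{ij}$, and write
\[W=\lambda_1,\qquad\cL=F^{ij}\nabla_{ij},\qquad|Y|_F^2=F^{ij}Y_iY_j,\qquad F^{ij}Z_j=\nabla_jF^{ij},\]
the last equation being the definition of $Z$. We call $M$ \emph{stable}, with constant $C_0$, if
\begin{equation}\label{stab}
\int_MP\zeta^2\le\int_M\big|\nabla\zeta+\tfrac12\zeta Z\big|_F^2+C_0\cF\zeta^2
\end{equation}
for all compactly supported Lipschitz functions $\zeta$. Constants may now depend also on $U$, on $C_0$, and on an upper bound for the area of $M$. In case (II) they may depend on $a$, but not on $\delta$. In case (I) they are independent of $a$.

\begin{theorem}\label{global}
There is $a_0(n,k,\sigma)>0$ with the following property. In case (I), if $a\le a_0$, $M$ is stable, and $W\le1$ outside a compact subset of $M$, then $W\le C$ on $M$.
\end{theorem}

\begin{theorem}\label{local}
In case (II), let $M$ be stable and let $U'\Subset U$. Then $M$ carries a measure $\mathfrak m_M$, with a density that does not depend on $U$ or $U'$, such that $\mathfrak m_M(U')\le C(U')$. Moreover, there is $\varepsilon_0>0$ such that if $r\le1$, $B_{2r}(X)\subset U'$ and
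\[\mathfrak m_M(B_{2r}(X))\le\varepsilon_0r^{8-2p},\]
then $W\le C(r)$ on $M\cap B_{r/2}(X)$.
\end{theorem}

We prove the two theorems together, after four lemmas.

\subsection{The Simons inequality}

The function $W$ is locally semiconvex. So it is twice differentiable almost everywhere, and the singular part of its Hessian is nonnegative. The lower bounds below, proved almost everywhere, therefore hold in the sense of distributions.

\begin{lemma}\label{simons}
Let $\gamma'<4/7$. Set $\gamma_i=1$ if $|\lambda_i|\le W/2$, and $\gamma_i=\gamma'$ otherwise. Where $W$ is sufficiently large,
\[\cL\log W\ge\sum_i(\gamma_i-1)F_i(\log W)_i^2-P+kbW+(caW-C)\cF,\]
with constants independent of $a$.
\end{lemma}

\begin{proof}
Diagonalize $h$ at a point where $W$ is twice differentiable, and let $m$ be the multiplicity of $\lambda_1$. By \cite[Lemma 5]{BCD},
\[h_{1li}=\delta_{1l}W_i\quad(l\le m),\qquad W_{ii}\ge h_{11ii}+2\sum_{l>m}\frac{h_{1li}^2}{W-\lambda_l}.\]
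The Gauss and Codazzi equations give $h_{ijl}=h_{ilj}+O(1)$ and
\[h_{11ii}=h_{ii11}+W^2\lambda_i-W\lambda_i^2+O(|\psi|W^2+W).\]
Put $\xi_i=h_{ii1}$. Differentiating $F(h)=b$ and using \eqref{second}, we find $\sum F_i\xi_i=0$ and
\[\sum F_ih_{ii11}\ge-\sum F_{ij}\xi_i\xi_j+2\sum_{l>m}\frac{F_l-F_1}{W-\lambda_l}h_{1l1}^2 .\]
Let $L=(1+\alpha)W$ with $\alpha>0$ small. The three formulas combine to give
\begin{gather*}
\cL W\ge\mathcal Q+W^2\sum F_i\lambda_i-WP-C(|\psi|W^2+W)\cF,\\
\mathcal Q=-\sum F_{ij}\xi_i\xi_j+2\sum_{l>1}F_l\,\frac{h_{1ll}^2+h_{1l1}^2}{L-\lambda_l}.
\end{gather*}
The first term of $\mathcal Q$ is nonnegative. Also $h_{1ll}^2\ge(1-\alpha)\xi_l^2-C_\alpha$ and $h_{1l1}^2\ge(1-\alpha)W_l^2-C_\alpha$. Hence Lemma \ref{conc}, \eqref{cone} and \eqref{47} show that $\mathcal Q\ge\sum\gamma_iF_iW_i^2/W-C\cF$ when $\alpha$ is small and $W$ is large. Finally, $\sum F_i\lambda_i\ge kb+ca\cF$ by Lemma \ref{alg}, and half of $ca\cF$ absorbs the term containing $\psi$ if $c_1$ is small.
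\end{proof}

We now define $V$ and $G$ by
\[\text{(I)}\quad V=e^{K\cosh r}W,\quad G=\tfrac14K\cF;\qquad\qquad\text{(II)}\quad V=W,\quad G=\tfrac12caW\cF .\]
In (I), $r$ is the distance from a fixed point of $\bH^{n+1}$ and $K$ is a large constant.

\begin{lemma}\label{V}
Given $\varepsilon\in(0,1)$, we can choose $K$ and $T_0\ge1$ so that, on $\{V>T_0\}$,
\begin{equation}\label{H}
\cL V\ge\gamma\frac{|\nabla V|_F^2}V+V\big(G+kbW-(1+\varepsilon)P\big),\qquad \cF+|Z|_F^2\le\varepsilon G .
\end{equation}
In case (I) we assume here that $a\le a_0$. In both cases $|Z|_F^2\le C\cF$.
\end{lemma}

\begin{proof}
By \eqref{second}, $\sum_j\nabla_jF^{ij}=\sum_{j\ne i}F_{ij}(h_{jji}-h_{ijj})$. So $Z=0$ in case (I). In case (II), \eqref{cone} and $a\le C\lambda_k$ give $|F_{ij}|\le C\Pi/m_i$, and then Lemma \ref{alg} gives
\[|Z|_F^2\le C\Pi\lambda_k^{-2}\le Ca^{-2}\cF .\]
Case (II) now follows from Lemma \ref{simons}.

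In case (I), if $a_0$ is small and $W$ is large, then Lemma \ref{alg} yields
\[\cL\cosh r\ge(\cF-kb-a\sigma_{k-1})\cosh r\ge\cF/2 .\]
Fix $K$ so large that $\cF\le\varepsilon G$ and $G$ dominates the term $C\cF$ in Lemma \ref{simons}, applied with some $\gamma'\in(\gamma,\frac47)$. For the indices with $|\lambda_i|>W/2$,
\[(\gamma'-1)F_i(\log W)_i^2\ge(\gamma-1)F_i(\log V)_i^2-C_KF_i,\qquad F_i\le4P/W^2 .\]
The other indices contribute no negative term. For large $T_0$, the total error is at most $\varepsilon P$.
\end{proof}

\subsection{An isoperimetric inequality for $\sigma_{k+1}$}

\begin{lemma}\label{iso}
Let $\varphi$ be a compactly supported Lipschitz function on $M$ with $|\varphi|\le1$. Suppose $W\le T$ on $S=\{\varphi\ne0\}$. Then
\[\Big|\int_M\sigma_{k+1}(\lambda)\varphi\Big|\le C\Big(T^{N-k-1}\int_SP\Big)^{1/N}\int_S\big(P+\cF+|\nabla\varphi|_F^2\big).\]
\end{lemma}

\begin{proof}
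Consider first any smooth map $y:M\to\bR^N$ and any Lipschitz function $u$ vanishing off $S$. Write $dy=dy^1\wedge\dots\wedge dy^N$, and let $\widehat{dy^\alpha}$ be the same product with $dy^\alpha$ omitted. The weighted degree
\[g(z)=\sum_{y(x)=z}u(x)\operatorname{sgn}\det Dy(x)\]
is integrable, and it vanishes off $y(S)$, a set of measure at most $\int_S|dy|$. For a test function $\phi$ on $\bR^N$, the area formula and Stokes' theorem give
\[\int_{\bR^N}g\,\partial_\alpha\phi=\pm\int_M(\phi\circ y)\,du\wedge\widehat{dy^\alpha}.\]
So $g\in BV(\bR^N)$, and the H\"older and Sobolev inequalities imply
\begin{equation}\label{degree}
\Big|\int_Mu\,dy\Big|\le\int_{\bR^N}|g|\le C\Big(\int_S|dy|\Big)^{1/N}\sum_\alpha\int_S|du\wedge\widehat{dy^\alpha}| .
\end{equation}

Now realize $\bH^{n+1}$ as the hyperboloid in $\bR^{n+1,1}$. Let $X$ be the position vector of $M$, and let $X'$ be its component in $\bR^{n+1,1}$. Put $d=N-k-1$. Modulo $X'$, we have $d\nu+\psi\,dX=-dX\circ h$. Hence $\sigma_{k+1}(\lambda)\,d\mathrm{vol}$ is a constant multiple of
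\[\det\big(X',\nu,\underbrace{d\nu+\psi\,dX,\dots,d\nu+\psi\,dX}_{k+1},\underbrace{dX,\dots,dX}_{d}\big).\]
Expanding in linear coordinates, we write this form as a finite sum of terms $T^{-d}f\,dy$. Here $f$ is a polynomial in $X,\nu,\psi$. The functions $y^1,\dots,y^{k+1}$ are coordinates of $\nu$, or in case (II) possibly of $X$. The remaining $y^\alpha$ are coordinates of $TX$. In a principal frame $e_i$,
\[|f|\le C,\qquad|df(e_i)|\le C(1+m_i),\qquad|dy^\alpha(e_i)|\le\begin{cases}Cm_i,&\alpha\le k+1,\\ CT,&\alpha>k+1.\end{cases}\]
In case (II) we have used $m_i\ge ca$.

A product of $k+1$ of the numbers $m_j$, with distinct indices, is at most $\Pi\lambda_k^2$. If the index $i$ is excluded, a product of $k$ of them is at most $\Pi\lambda_k^2/m_i$, and a product of $k+1$ of them is at most $\Pi\lambda_k^3/m_i\le T\,\Pi\lambda_k^2/m_i$. Thus, on $S$,
\[|dy|\le CT^dP,\qquad|du\wedge\widehat{dy^\alpha}|\le CT^d\sum_i|u_i|\frac{\Pi\lambda_k^2}{m_i}.\]
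By \eqref{a1},
\[\frac{\Pi\lambda_k^2}{m_i}\le C\sqrt{F_iP},\qquad(1+m_i)\frac{\Pi\lambda_k^2}{m_i}\le C(\cF+P).\]
The lemma follows from \eqref{degree} with $u=f\varphi$.
\end{proof}

\subsection{The integral estimate}

For $T\ge T_0$, put $\Psi=V(V^{p-1}-T^{p-1})_+$. The next lemma fixes the value of $\varepsilon$ in Lemma \ref{V}.

\begin{lemma}\label{ssy}
Let $M$ be stable and let $\varepsilon=\varepsilon(n,k,\sigma,C_0)$ be small. There is a fixed compactly supported Lipschitz function $\omega:\bR\to[0,1]$, vanishing on $(-\infty,1]$, such that
\[\int_{\{V>T\}}\big[(P+G)\Psi+V^{p-2}|\nabla V|_F^2\big]\eta^2\le CT^p\Big|\int\sigma_{k+1}\,\omega(V/T)\eta^2\Big|+C\int\Psi\cF|\nabla\eta|^2\]
whenever $\eta$ is Lipschitz and $\{V\ge T\}\cap\operatorname{supp}\eta$ is compact.
\end{lemma}

\begin{proof}
By \eqref{p}, we can fix $\alpha\in(0,\frac1{2k})$ and $R>1$ with
\[(1+3\alpha)(1+\alpha)p^2/4\le p-1+\gamma-3\alpha,\qquad R^{1-p}\le\alpha .\]
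Assume $\varepsilon\le\alpha$, and write
\[I=V^{p-2}|\nabla V|_F^2\,\eta^2,\qquad\mathcal R=\int\Psi\big(\cF|\nabla\eta|^2+\varepsilon G\eta^2\big).\]
Test \eqref{H} with $(V^{p-1}-T^{p-1})_+\eta^2$, and apply Young's inequality to the terms containing $\nabla\eta$ and $Z$. This gives
\[\int_{\{V>T\}}\big(p-1+\gamma-\gamma(T/V)^{p-1}-\alpha\big)I+\int\big(G+kbW-(1+\alpha)P\big)\Psi\eta^2\le C\mathcal R .\]
The function $z=(V^{p/2}-(RT)^{p/2})_+$ satisfies $z^2\le\Psi$. So \eqref{stab} with $\zeta=z\eta$ gives
\[\int Pz^2\eta^2\le(1+\alpha)\frac{p^2}4\int_{\{V>RT\}}I+C\mathcal R .\]
Multiply the second inequality by $1+3\alpha$ and add it to the first:
\begin{equation}\label{sum}
\alpha\int_{\{V>T\}}I+\int\Big[\big(G+kbW-(1+\alpha)P\big)\Psi+(1+3\alpha)Pz^2\Big]\eta^2\le C\mathcal R .
\end{equation}
Choose $R'$ so that $(1+3\alpha)z^2\ge(1+2\alpha)\Psi$ where $V\ge R'T$. Let $\rho=\rho(V/T)\in[0,1]$ be a cutoff equal to $1$ for $V\le R'T$ and to $0$ for $V\ge2R'T$. Since $1+2\alpha\le\frac k{k-1}$, it follows from \eqref{a3} that the square bracket in \eqref{sum} is at least
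\[(G+\alpha P)\Psi+\Big(kbW-\frac k{k-1}P\Big)\rho\Psi\ge(G+\alpha P-C\cF)\Psi+\frac{k(k+1)}{k-1}\sigma_{k+1}\,\rho\Psi .\]
The constants so far depend only on $n,k,\sigma,C_0$. For small $\varepsilon$, the term $G\Psi$ therefore absorbs $C\cF\Psi$ and the second part of $C\mathcal R$. Finally, $\rho\Psi$ has the form $CT^p\omega(V/T)$.
\end{proof}

\subsection{Proof of Theorems \ref{global} and \ref{local}}

In case (I), increase $T_0$ so that $\{V\ge T_0\}$ is compact; we may then take $\eta=1$ throughout. Put
\[E=P+G+|\nabla\log V|_F^2,\qquad d\mathfrak m_M=EV^p\,1_{\{V>2T_0\}}\,d\mathrm{vol}.\]
Note that $E\ge c$ on $\{V>T_0\}$, and that $\Psi\ge V^p/2$ where $V\ge2T$.

\emph{Step 1: the mass bound.} Apply Lemma \ref{ssy} with $T=T_0$. The term containing $\sigma_{k+1}$ is bounded by a multiple of the area, because $W$ is bounded where $\omega(V/T_0)\neq0$. In case (I), this gives $\mathfrak m_M(M)\le C$. In case (II), take $\eta=\eta_0^{k+4}$, where $\eta_0$ is a cutoff function equal to $1$ on $U'$. Where $\eta_0^2W$ is large, $C\Psi\cF|\nabla\eta|^2\le\frac12G\Psi\eta^2$. Elsewhere,
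\[\Psi\cF|\nabla\eta|^2\le CW^{p+k-1}\eta_0^{2k+6}\le C .\]
Hence $\mathfrak m_M(U')\le C$.

\emph{Step 2: bounds for all powers of $W$.} Let $T_j=8^jT$, where $T\ge2T_0$. In case (I), put $d=3$, $U_j=U$ and $\eta_j=1$. In case (II), put
\[d=4,\qquad T=K_1r^{-2},\qquad U_j=B_{(1+2^{-j})r}(X),\]
and let $\eta_j$ be a cutoff supported in $U_j$, equal to $1$ on $U_{j+1}$, with $|\nabla\eta_j|\le2^{j+2}/r$. In both cases $d\ge N-k-1$, and
\[\cF|\nabla\eta_j|^2\le\varepsilon_jG\quad\text{on }\{V>T_j\},\]
where $\varepsilon_j=0$ in case (I) and $\varepsilon_j=C2^{-j}/K_1$ in case (II). Define
\[Y_j=T_j^{d-p}\,\mathfrak m_M\big(U_j\cap\{V>T_j\}\big).\]
We apply Lemma \ref{ssy} at the level $T_j$, and then Lemma \ref{iso} to $\varphi=\omega(V/T_j)\eta_j^2$. On $S=\{\varphi\ne0\}$ we have $W\le CT_j$ and $|\nabla\varphi|_F^2\le CE$, while $T_j^d\int_SE\le Y_j$. The result is
\[Y_{j+1}\le C\big(Y_j^{1/N}+\varepsilon_j\big)Y_j ,\]
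with $C$ independent of $j$, $r$ and $T$. In case (I), $Y_0\le CT^{3-p}$ is small if $T$ is large. In case (II), we first fix $K_1$ large, and then $Y_0\le K_1^{4-p}\varepsilon_0$ is small if $\varepsilon_0$ is small. By induction $Y_j\le2^{-j}$, and so $Y_{j+1}\le C2^{-j/N}Y_j$. Thus $Y_j$ decays faster than any power of $T_j$. Consequently, for every $s<\infty$,
\begin{equation}\label{Ls}
\int W^s\le C_s,
\end{equation}
where the integral is over $M$ in case (I) and over $M\cap B_r(X)$ in case (II). From here on, constants may depend on $r$.

\emph{Step 3: the pointwise bound.} In case (I), let $\tilde V=V$. In case (II), let $\tilde V=\eta^2W$, where $\eta$ is a smooth cutoff supported in $B_r(X)$ and equal to $1$ on $B_{r/2}(X)$. We claim that
\[\cL\tilde V\ge-2P\tilde V\quad\text{where $\tilde V$ is large.}\]
In case (I), this follows from \eqref{H}. In case (II), the bound $|F^{ij}A_{ij}|\le C\cF$ gives $\cL\log\eta\ge-C\cF\eta^{-2}$. Moreover,
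\[(\gamma-1)|\nabla\log W|_F^2\ge-|\nabla\log\tilde V|_F^2-C\cF\eta^{-2}.\]
Both errors are absorbed by $G=\frac12ca\tilde V\cF\eta^{-2}$, and the claim follows.

For large $l$, test this inequality with $z=(\tilde V-l)_+$. With $S_l=\{\tilde V>l\}$, we obtain $\int|\nabla z|_F^2\le C\int_{S_l}W^{k+3}$. Recall that $F_i\ge cW^{-k-1}$. The Sobolev inequality for submanifolds \cite{HS} and \eqref{Ls} now give, for $l'>l$,
\[(l'-l)|S_{l'}|^{1-\frac1N}\le C\int\big(|\nabla z|+Wz\big)\le C\int_{S_l}W^{k+3}\le C|S_l|^{1-\frac1{2N}}.\]
By Stampacchia's iteration, $S_l$ is empty for some $l\le C$. \qed

\section{The existence theorem}\label{exist}

In this section we prove Theorem \ref{main}. The parameter $a\in(0,\bar a]$ is fixed until the last subsection.

\subsection{The barriers}

For a round ball $B\subset\partial_\infty\bH^{n+1}$, let $d_B$ be the signed distance from the totally geodesic hyperplane bounded by $\partial B$, positive on the side of $B$. With respect to $-\nabla d_B$, its level sets have principal curvatures $\tanh d_B$. Let $\tanh d_\sigma=\sigma$, and put
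\[O_+=\bigcup_{B\subset\Omega}\{d_B>d_\sigma\},\qquad O_-=\bigcup_{B\supset\Omega}\{d_B<d_\sigma\},\qquad\cT=\bH^{n+1}\setminus(O_+\cup O_-).\]
The set $O_+$ contains a neighborhood of each point of $\Omega$, and $O_-$ contains a neighborhood of each ideal point outside $\overline\Omega$.

Use half-space coordinates $(x,x_{n+1})$ in which $\Omega$ is bounded. Then $\cT$ is bounded in the Euclidean sense. Let $s(x)$ be the signed distance to $\Lambda$, positive in $\Omega$. At the point of $\Lambda$ nearest to $x$, take tangent balls $B_-\subset\Omega\subset B_+$ whose boundaries have a fixed small radius $r_0$; here $B_+$ contains $\infty$. Near $\Lambda$,
\[\sinh d_{B_\pm}=\frac s{x_{n+1}}\pm\frac{s^2+x_{n+1}^2}{2r_0x_{n+1}}.\]
Therefore, on $\cT$,
\begin{equation}\label{trap}
s=x_{n+1}\sinh d_\sigma+O(x_{n+1}^2)\quad\text{and}\quad d_{B_\pm}\to d_\sigma\qquad\text{as }x_{n+1}\to0 .
\end{equation}

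Let $\mu_\Omega:\bH^{n+1}\to(0,1)$ be the harmonic measure of $\Omega$. Its covariant derivatives of each order are bounded. For a ball, $\mu_B=\mu_0(d_B)$, where $\mu_0$ increases from $0$ to $1$. By \eqref{trap}, $\mu_\Omega\to\mu_0(d_\sigma)$ at infinity along $\cT$. So we can choose a smooth nonincreasing function $\chi_0$ on $[0,1]$ which equals $4$ near $0$, equals $-4$ near $1$, and vanishes on a neighborhood of $\mu_\Omega(\cT)\cup\mu_0([d_\sigma-1,d_\sigma+1])$. Set
\[\chi=\chi_0\circ\mu_\Omega .\]
This function vanishes near $\cT$ and does not depend on $a$.

\subsection{An equation for graphs in $\bH^{n+1}\times\bR$}

For $w:\bH^{n+1}\to\bR$, let $\kappa[w]\in\bR^N$, $N=n+1$, be the principal curvatures of its graph with respect to the upward normal $\nu$. For $\delta,\tau\in(0,1)$, consider
\begin{equation}\label{J}
f(\kappa[w])=\delta w+\chi,\qquad f=\Theta+\tau\sigma_1 .
\end{equation}
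We work with functions whose $C^{2,\alpha}$ norms on unit balls are uniformly bounded. In this class, a supremum may be treated as a maximum: translate a maximizing sequence by isometries and pass to a limit. This gives the following comparison principle. If
\[f(\kappa[w_1])-\delta w_1\ge f(\kappa[w_2])-\delta w_2\]
on $\bH^{n+1}$, or on a half-space on whose boundary $w_1=w_2$, then $w_1\le w_2$ there.

\begin{lemma}\label{solve}
Equation \eqref{J} has a smooth solution in this class, with $|\delta w|\le5$ and $|\nabla w|\le C(\delta)$. There is $c_2(n,k,\sigma)>0$ such that the curvature of its graph is bounded, independently of $\tau$, on compact subsets of $\{\delta t+\chi>-c_2a\}$.
\end{lemma}

\begin{proof}
We first derive a priori estimates. Comparison with constants gives $|\delta w|\le5$. By \eqref{Theta}, we then have $\sigma_1(\kappa)\ge-9N$, so it suffices to bound $\kappa_1$ from above. Note that $\sum f_i=1+N\tau$ is bounded. Write $\cL_f=f^{ij}\nabla_{ij}$ and $P_f=\sum f_i\kappa_i^2$.

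Since $\partial_t$ is parallel, $\phi=\langle\nu,\partial_t\rangle>0$ satisfies $\nabla^2\phi+\phi A^2+\nabla_{\partial_t^\top}A=O(\phi)$. Contracting with $f^{ij}$, we get
\begin{equation}\label{jacobi}
\cL_f\phi+P_f\phi\le-\delta(1-\phi^2)+\big(C(n)+|\nabla\chi|\big)\phi .
\end{equation}
At the infimum of $\phi$, this yields $\phi\ge2\phi_0$ for some $\phi_0(\delta)>0$.

For the curvature we follow \cite{SUW}. Let $\eta$ be a cutoff function on $\bH^{n+1}\times\bR$, and consider a maximum point of
\[\log\kappa_1-\log(\phi-\phi_0)+2\log\eta\]
at which $\kappa_1\ge1$. Concavity of $f$, the commutation formula and \eqref{jacobi} give, in the barrier sense,
\begin{align*}
\cL_f\log\kappa_1&\ge-|\nabla\log\kappa_1|_f^2-P_f+\kappa_1\sum f_i\kappa_i-C,\\
-\cL_f\log(\phi-\phi_0)&\ge|\nabla\log(\phi-\phi_0)|_f^2+(1+\phi_0)P_f-C .
\end{align*}
Since $|\nabla\phi|_f^2\le P_f$, the first order condition shows that the two gradient terms differ by at most $C\eta^{-1}\sqrt{P_f}+C\eta^{-2}$. The same expression bounds $|\cL_f\log\eta|$. Hence
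\[\tfrac12\phi_0P_f+\kappa_1\sum f_i\kappa_i\le C\eta^{-2},\]
with $C$ independent of $\tau$. By Lemma \ref{alg},
\[\sum f_i\kappa_i=f+\sum\Theta_i(\kappa_i-\Theta)\ge\delta t+\chi+2c_2a .\]
This proves the last assertion of the lemma. Since $P_f\ge\tau\kappa_1^2$, we also get a global curvature bound depending on $\tau$. The Evans--Krylov and Schauder theorems \cite{GT} then bound all higher derivatives.

These estimates hold uniformly when $\chi$ is replaced by $s\chi$, $0\le s\le1$. For $s=0$, the constant $\Theta(0)/\delta$ is a solution. The linearized operator is uniformly elliptic with zeroth order coefficient $-\delta$, so it is invertible on the uniform H\"older spaces. The continuity method completes the proof.
\end{proof}

\begin{lemma}\label{props}
The solution $w$ has the following properties.
\begin{enumerate}
\item[(i)] For each compact subset of $O_\pm$, there is $c>0$ such that $\pm\delta w\ge c$ on it for all small $\delta$ and $\tau$.
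\item[(ii)] Let $R$ be the reflection in $\{d_B=0\}$. If $R(\Omega\cap B)\subset\Omega$, then $w\le w\circ R$ on $\{d_B>0\}$.
\item[(iii)] The subgraph $\mathcal D=\{t<w\}$ satisfies
\begin{equation}\label{area}
\int_{\partial\mathcal D}\varphi\le\int_{\mathcal D}\big(|\overline\nabla\varphi|+9(n+1)\varphi\big)\qquad\text{for all }0\le\varphi\in C_c^1 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $m(d)=\Theta(\tanh d,\dots,\tanh d,0)$ satisfies $m'>0$, $|m|\le2$ and $m(d_\sigma)=0$. Choose a bounded smooth function $g\le m$ with bounded derivatives such that $g'>0$, $g(d_\sigma)=0$, $g(d_\sigma-1)\le-6$, and $|g''|\le g'$ outside a compact interval.

Let $B\subset\Omega$ and $d=d_B$. Since $\mu_\Omega\ge\mu_0(d)$, we have $\chi\le0$ where $d\ge d_\sigma-1$, and $\chi=-4$ where $d$ is large. Thus $g(d)+\chi\le m(d)$ everywhere, and $g(d)+\chi\le-2$ where $|d|$ is large. The graph of $\underline w=\delta^{-1}(g(d)-\varepsilon)$ has principal curvatures
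\[\frac{g'\tanh d}{(\delta^2+g'^2)^{1/2}}\quad(n\text{ times}),\qquad\frac{\delta^2g''}{(\delta^2+g'^2)^{3/2}}.\]
For large $|d|$ they lie in $[-1,1]$, so that $\Theta\ge-2$. For bounded $d$, $\Theta\to m(d)$ uniformly as $\delta\to0$. Hence, for any $\varepsilon>0$, the function $\underline w$ is a subsolution of \eqref{J} once $\delta$ and $\tau$ are small. So $\delta w\ge g(d_B)-\varepsilon$, which proves (i) on $O_+$. For $O_-$, take $B\supset\Omega$ and $g\ge m$ with $g(d_\sigma)=0$ and $g(d_\sigma+1)\ge6$. In the same way, $\delta^{-1}(g(d_B)+\varepsilon)$ is a supersolution.

(ii) The function $1_{R\Omega}-1_\Omega$ is odd under $R$ and nonnegative on $B$. So $\mu_\Omega\le\mu_\Omega\circ R$ on $\{d_B>0\}$, and hence $\chi\ge\chi\circ R$ there. Now compare $w$ with $w\circ R$.

(iii) Extend $\nu$ by vertical translation. Then $\operatorname{div}\nu=-\sigma_1(\kappa)\le9(n+1)$, and we apply the divergence theorem to $\varphi\nu$ on $\mathcal D$.
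\end{proof}

Inequality \eqref{area} gives local area bounds, and it is preserved under $L^1_{\rm loc}$ convergence. As in \cite{Ei}, it also prevents sheets from merging.

\begin{lemma}\label{compact}
In a fixed open subset of $\bH^{n+1}$ or $\bH^{n+1}\times\bR$, let $\mathcal D_j$ be smooth open sets satisfying \eqref{area}. Suppose their boundaries have locally uniformly bounded curvature and satisfy $\Theta(\kappa)=\psi_j$, with parameters $a_j\in[0,\bar a]$, where the ambient functions $\psi_j$ tend to $0$ smoothly. Then a subsequence converges to a smooth open set, and the boundaries converge smoothly with multiplicity one.
\end{lemma}

\begin{proof}
Locally, $\partial\mathcal D_j$ consists of a bounded number of disjoint graphs. By the Evans--Krylov theorem, a subsequence of them converges smoothly, and the limit sheets have positive mean curvature. Suppose several limit sheets pass through one point. Adjacent sheets have opposite orientations. Two adjacent sheets with the complement of $\mathcal D_j$ between them cannot touch in the limit, since their mean curvatures at the contact point would have a nonpositive sum. So there are exactly two sheets, with $\mathcal D_j$ between them. Let $\varphi$ be a cutoff at scale $r$ about the contact point, and let $j\to\infty$. The left side of \eqref{area} is at least $cr^N$. The right side is $O(r^{N+1})$, because the gap between the sheets is $O(r^2)$. This is a contradiction for small $r$.
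\end{proof}

\subsection{The blow-up limit}

\begin{lemma}\label{limit}
There is a smooth open set $D_a\subset\bH^{n+1}$, with $O_+\subset D_a$ and $D_a\cap O_-=\emptyset$, which satisfies \eqref{area}. Its boundary $\Sigma_a$ has $\kappa[\Sigma_a]\in\cS$ and is stable with a constant $C_0(n,k,\sigma)$.
\end{lemma}

\begin{proof}
Let $\tau\to0$ along a subsequence. By Lemma \ref{solve}, we obtain a Lipschitz function $w_\delta$ with the properties in Lemma \ref{props}. In $\{\delta t+\chi>-c_2a\}$, its graph is smooth and satisfies $\Theta(\kappa)=\delta t+\chi$.

Fix a probability measure on $\bH^{n+1}$ with a positive continuous density. The interval $[0,\delta^{-1/2}]$ contains $\lfloor\delta^{-1/4}\rfloor$ disjoint open intervals of length $\delta^{-1/4}$. For one of them, the preimage under $w_\delta$ has measure at most $2\delta^{1/4}$. Let $t_\delta$ be its midpoint, and let $M_\delta$ be the graph of $u_\delta=w_\delta-t_\delta$. As $\delta\to0$, we have $\delta t_\delta\to0$, and $|u_\delta|\to\infty$ in measure. By \eqref{area}, a subsequence of the subgraphs therefore converges in $L^1_{\rm loc}$ to a cylinder $D_a\times\bR$.

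By Lemma \ref{props}(i), $u_\delta\to\pm\infty$ locally uniformly on $O_\pm$. So in any bounded set and for small $\delta$, the hypersurface $M_\delta$ lies in the interior of $\{\chi=0\}$. It is then smooth and falls under case (II), with $\psi=\delta(t+t_\delta)$. Multiplying \eqref{jacobi}, with $\tau=0$, by $\cF$ and using \eqref{a3}, we get
\[\cL\log\phi+|\nabla\log\phi|_F^2+P\le C_0\cF,\qquad C_0=C_0(n,k,\sigma).\]
Multiply by $\zeta^2$, integrate by parts and complete the square. This gives \eqref{stab}.

By Theorem \ref{local}, we may assume that the measures $\mathfrak m_{M_\delta}$ converge to a Radon measure $\mathfrak m$. Let $\mathcal B$ be the closed set of points having no neighborhood on which the curvature of $M_\delta$ stays bounded as $\delta\to0$. For $X\in\mathcal B$ and all small $r$, Theorem \ref{local} gives
\[\mathfrak m(\overline{B_{2r}(X)})\ge\varepsilon_0r^{8-2p}.\]
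By the Vitali covering lemma, $\mathcal B$ has locally finite $\mathcal H^{8-2p}$ measure. Since $8-2p<1$, we conclude that $\mathcal H^1(\mathcal B)=0$. In particular, some slice $\{t=t_0\}$ misses $\mathcal B$.

Lemma \ref{compact} applies off $\mathcal B$, and so near every point of this slice. Hence, after modification on a null set, $D_a$ is a smooth open set, and $M_\delta\to\Sigma_a\times\bR$ smoothly off $\mathcal B$. Thus $(\kappa[\Sigma_a],0)\in\cS$.

Inequality \eqref{stab} passes to the limit for test functions supported off $\mathcal B$. The cylinder is smooth and has dimension at least four, so $\mathcal B$ has zero capacity in it, and \eqref{stab} holds for all test functions. On the cylinder, $Z=0$ by the Codazzi equation for $\Sigma_a$. The coefficient of $\cL$ in the vertical direction is at most $\sigma_{k-1}$, which by \eqref{a1} is bounded by a multiple of the quantity $\cF$ of $\Sigma_a$. Use test functions $\zeta(x)\eta(t/L)$ and let $L\to\infty$. This gives \eqref{stab} on $\Sigma_a$, with a larger $C_0(n,k,\sigma)$. The same test functions give \eqref{area} for $D_a$.
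\end{proof}

\subsection{The behavior at infinity}

We use Savin's small perturbation theorem \cite{Sa} in the following form. Let $\mathcal G(D^2v,Dv,v,x)$ be smooth and elliptic at all arguments, with $\mathcal G(0,0,0,x)=0$. For each $\varepsilon>0$, there is $c>0$ such that every solution of $\mathcal G=0$ in $B_1$ with $|v|\le c$ satisfies $\|v\|_{C^2(B_{1/2})}\le\varepsilon$. Here $c$ depends only on $\varepsilon$, the dimension, and the ellipticity constants and $C^2$ norm of $\mathcal G$ near the points $(0,0,0,x)$.

\begin{lemma}\label{infinity}
The principal curvatures of $\Sigma_a$ tend to $\sigma$ at infinity, and $\overline{\Sigma_a}$ is a $C^1$ hypersurface with boundary $\Lambda$. Near $\Lambda$, both statements hold uniformly in $a\in(0,\bar a]$.
\end{lemma}

\begin{proof}
We first show that $\Sigma_a$ has only one sheet near infinity, by combining inversion and reflection as in \cite{FLN}. Let $y\in\Lambda$. Inverting in an exterior tangent ball, we find half-space coordinates in which $y=0$ and $\Omega$ lies in a Euclidean ball tangent to $\Lambda$ at $0$, with outer normal $e_1$. For some $s_0>0$ and all $s>-s_0$, the reflection of the cap $\Omega\cap\{x_1>s\}$ in $\{x_1=s\}$ is contained in $\Omega$. By Lemma \ref{props}(ii), each $w_\delta$ is nonincreasing in $x_1$ on $\{x_1>-s_0\}$. The same is then true of $1_{D_a}$. Therefore
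\[\langle\nu,\partial_{x_1}\rangle\ge0\quad\text{on }\Sigma_a\cap\{x_1>-s_0\}.\]
Since $\partial_{x_1}$ is a Killing field, this function solves the linearized equation. If it vanished at a point, it would vanish on a whole component, and that component would contain a ray in the direction $e_1$. This is impossible, because $\Sigma_a\subset\cT$ is bounded. So the function is positive. Lines parallel to $e_1$ and close to $y$ pass from $O_+$ to $O_-$. It follows that $\Sigma_a$ is a smooth graph $x_1=v(x_2,\dots,x_{n+1})$ in a neighborhood of $y$ that does not depend on $a$.

Take a point $(x,x_{n+1})$ of this graph, and let $y'\in\Lambda$ be nearest to $x$. Dilate about $y'$ by the factor $1/x_{n+1}$, which is an isometry. By \eqref{trap}, over a ball of radius $1/2$ the dilated graph is $O(x_{n+1})$-close to a tilted half-hyperplane. This half-hyperplane is bounded by $T_{y'}\Lambda$ and has principal curvatures $\sigma$. Both hypersurfaces solve $\Theta(\kappa)=0$. By Savin's theorem, their $C^2$ distance over a smaller ball tends to zero with $x_{n+1}$, uniformly in $a$. The lemma follows from the compactness of $\Lambda$.
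\end{proof}

\subsection{Proof of Theorem \ref{main}}

For the curvature function $H_k/H_{k-1}$, take $\Sigma=\Sigma_{\bar a}$.

For $H_k^{1/k}$, we let $a\to0$. By Lemma \ref{infinity}, there is a compact set, independent of $a$, outside of which the principal curvatures of $\Sigma_a$ are at most $1$. Let $U$ be an open ball containing it. By Lemma \ref{limit}, the hypersurfaces $\Sigma_a\cap U$ have bounded area and are stable with a fixed constant. So Theorem \ref{global} bounds the curvature of $\Sigma_a$ independently of $a\le a_0$. By Lemma \ref{compact}, a subsequence of $D_a$ converges to a smooth open set $D$ whose boundary satisfies \eqref{eq}. Since $O_+\subset D$ and $D\cap O_-=\emptyset$, this boundary spans $\Omega$. The uniform estimates of Lemma \ref{infinity} pass to the limit. \qed

\section{The nonexistence theorem}\label{nonexist}

We now prove Theorem \ref{counter}. We construct a solution with a conical point, and then foliate its two sides by strict barriers, in the spirit of \cite{BDG,DP}. Throughout, $j=n-k-1\ge10$.

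We take $N=n$ and $a=0$, and write $\Theta_\sigma$ for $\Theta$. Let $\Theta_0(\kappa)=\sup\{t:\kappa-t\one\in\Gamma_k\}$. Then
\begin{equation}\label{T0}
\Theta_0-\sigma\le\Theta_\sigma<\Theta_0,\qquad t\,\Theta_\sigma(\kappa)=\Theta_{t\sigma}(t\kappa)\quad\text{for }t>0 .
\end{equation}

\subsection{A Euclidean foliation}

On $\bR^{n-1}\times\bR^2$, denote the norms of the two components by $x=\varrho\sin\theta$ and $y=\varrho\cos\theta$. An invariant hypersurface has principal curvatures $\kappa_x$, of multiplicity $n-2$, and $\kappa_y$ along the orbits, and $\kappa_0$ along its profile curve. Put
\[X=kx^2/j,\qquad Y=y^2,\qquad U=(X-Y)\sqrt{2X+Y}.\]
The function $U$ is homogeneous of degree $3$. Away from the origin it is smooth and has no critical points. Its sign is that of $\theta-\theta_0$, where $\tan^2\theta_0=j/k$. Let $\kappa^E(\theta)$ be the Euclidean principal curvatures of its level sets at $\varrho=1$, with respect to $-\nabla U$.

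\begin{lemma}\label{euclid}
The function $e(\theta)=\Theta_0(\kappa^E(\theta))$ is negative on $(0,\theta_0)$ and positive on $(\theta_0,\pi/2]$. Moreover, $\kappa^E(\theta_0)\in\partial\Gamma_k\cap\Gamma_{k-1}$ and $e'(\theta_0)>0$.
\end{lemma}

\begin{proof}
Let $x>0$ and $u=Y/X$. Along a level curve $x=x(y)$, we have $dX/dY=(1+u)/2$. Differentiating, we find $\kappa_x>0$ and
\[\frac{\kappa_y}{\kappa_x}=-\frac{xx'}y=-\frac{j(1+u)}{2k},\qquad\frac{\kappa_0}{\kappa_x}=-\frac{xx''}{1+x'^2}=-\frac{j(1-u)(2+u)(1+3u)}{4k+ju(1+u)^2}.\]
With $n-2$ entries equal to $1$,
\[\sigma_k(1,\dots,1,s,t)=\binom{n-2}{k-1}\Big[\frac jk+s+t\Big(1+\frac{k-1}{j+1}s\Big)\Big].\]
So $\sigma_k(\kappa^E)$ is a smooth positive multiple of $(1-u)\mathcal E$, where
\begin{align*}
\mathcal E&=(j+1)\big(4k+ju(1+u)^2\big)-(2+u)(1+3u)\big(2k+kj(1-u)+j(1+u)\big)\\
&=k\big[j(2-5u+4u^2+3u^3)-14u-6u^2\big]+j(1+u)\big[(j-2)u^2+(j-6)u-2\big].
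\end{align*}
For $j\ge10$ and $u\ge0$,
\[\frac{\mathcal E}j\ge\frac k{10}(20-64u+34u^2+30u^3)+(1+u)(8u^2+4u-2).\]
The first cubic equals $30u(u-\frac12)^2+64u^2-\frac{143}2u+20$, which is positive because $(143/2)^2<5120$. We may therefore replace $k$ by $2$, and we get
\[5\mathcal E/j\ge10-54u+94u^2+70u^3>0 .\]
Thus $\sigma_k(\kappa^E)$ has the sign of $\theta-\theta_0$, with a simple zero at $\theta_0$. At that point $\kappa^E$ is a positive multiple of $(1,\dots,1,-j/k,0)\in\Gamma_{k-1}$. The lemma follows, since $\Gamma_k$ is a component of $\{\sigma_k>0\}$.
\end{proof}

\subsection{A singular solution}

Regard $\{\varrho<1\}$ as the Poincar\'e ball, with $\varrho=\tanh(r/2)$. For an invariant hypersurface, write $-\nu=\sin\omega\,e_r+\cos\omega\,e_\theta$, where $e_r,e_\theta$ are the unit coordinate directions. Along a profile curve $\theta=\theta(r)$,
\begin{equation}\label{ode}
\begin{gathered}
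\theta'=-\frac{\tan\omega}{\sinh r},\qquad\kappa_0=\frac{(\sinh r\sin\omega)'}{\sinh r},\\
\kappa_x=\sin\omega\coth r+\frac{\cos\omega\cot\theta}{\sinh r},\qquad\kappa_y=\sin\omega\coth r-\frac{\cos\omega\tan\theta}{\sinh r}.
\end{gathered}
\end{equation}

\begin{lemma}\label{sing}
For small $\sigma>0$, there is a solution $(\theta_*(r),\omega_*(r))$ of \eqref{eq} on $0<r<\infty$ with $\theta_*(0+)=\theta_0$. The limit $\theta_\infty=\theta_*(\infty)$ exists, and
\[\sup_r\big(|\theta_*-\theta_0|+|\omega_*|+\tanh r\,|\omega_*'|\big)\to0\qquad\text{as }\sigma\to0 .\]
\end{lemma}

\begin{proof}
Let $b=\binom nk\sigma^k$, and let a dot denote $r\,d/dr$. At the vector
\[(\cot\theta_0,\dots,\cot\theta_0,-\tan\theta_0,0),\]
$\sigma_k$ vanishes and all its partial derivatives are positive. For the last two entries this is read off from the formula above, and for the others it follows from Euler's identity. So the equation $\sigma_k(r\kappa)=br^k$ can be solved for $\dot\omega$ near $(r,\theta,\omega)=(0,\theta_0,0)$. We get a smooth autonomous system with an equilibrium at this point. With $\vartheta=\theta-\theta_0$, its linearization is
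\[\dot r=r,\qquad\dot\vartheta=-\omega,\qquad\dot\omega=c_3\vartheta-c_4\omega,\qquad c_3,c_4>0 .\]
The unstable manifold is therefore a curve parametrized by $r$, and it depends continuously on $b$. For $b=0$, it is the cone $(\theta,\omega)\equiv(\theta_0,0)$, which is a solution for all $r$. This proves existence and the asserted convergence on each bounded interval $(0,R]$. There $\kappa\in\Gamma_{k-1}$ and $\sigma_k>0$, so $\kappa\in\Gamma_k$.

Given a small $\varepsilon>0$, take $R\ge1$ large and then $\sigma$ small, so that $|\kappa|+|\omega|+|\vartheta|\le\varepsilon$ at $r=R$. As long as $\omega$ and $\vartheta$ remain small, the orbit radii $\sinh r\sin\theta$ and $\sinh r\cos\theta$ increase, and $\kappa_y<\kappa_x$. The Codazzi equations are
\[\kappa_x'=(\kappa_0-\kappa_x)\big(\log(\sinh r\sin\theta)\big)',\qquad\kappa_y'=(\kappa_0-\kappa_y)\big(\log(\sinh r\cos\theta)\big)' .\]
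If $\kappa_x\ge\kappa_0$, then $\kappa_x'\le0$. If $\kappa_0\ge\kappa_x$, then $\kappa_x',\kappa_y'\ge0$, and so $\kappa_0'\le0$ by \eqref{eq}. Hence the largest principal curvature does not increase. Consequently $\kappa$ stays in a compact subset of $\Gamma_k$, and $|\kappa|\le C\varepsilon$. Integrating \eqref{ode} gives $|\omega|+|\omega'|+|\vartheta|\le C\varepsilon$. So the solution continues to all $r$ with these bounds, and $\theta'$ is integrable at infinity.
\end{proof}

\subsection{Proof of Theorem \ref{counter}}

Let $\Omega=\{\theta>\theta_\infty\}\subset\partial_\infty\bH^{n+1}$. Fix $\zeta\in C_c^\infty(0,\pi/2)$ equal to $1$ near $\theta_0$. Writing $U$ as a function of $(\varrho,\theta)$, define
\[\cU=U\big(\varrho,\ \theta-\zeta(\theta)(\theta_*(r)-\theta_0)\big).\]
For small $\sigma$, this function is continuous on the closed ball. In the punctured open ball it is smooth, has no critical points, and has the sign of $\theta-\theta_*(r)$. Let $\kappa(r,\theta)$ be the hyperbolic principal curvatures of its level sets with respect to $-\nabla\cU$. We claim that
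\begin{equation}\label{sign}
\Theta_\sigma(\kappa)\ \text{ has the same sign as }\ \cU .
\end{equation}

Let $\omega_0(\theta)$ be the angle $\omega$ for the level sets of $U$. Then $\sin\omega_0$ has the sign of $\theta-\theta_0$, and $\omega_0'(\theta_0)=3$. Put $s=1/\cosh r$. By \eqref{ode}, the hyperbolic principal curvatures of the level sets of $U$, multiplied by $\tanh r$, are
\[\hat\kappa=(1-s)\sin\omega_0\,\one+s\,\kappa^E(\theta),\qquad\text{so that}\qquad\Theta_0(\hat\kappa)=(1-s)\sin\omega_0+s\,e(\theta).\]
For $\theta\notin\operatorname{supp}\zeta$, we have $\kappa\tanh r=\hat\kappa$. On $\operatorname{supp}\zeta$, the angle $\omega$ for $\cU$ is a fixed smooth function of $(\theta,\theta_*(r),\omega_*(r))$, which equals $\omega_0(\theta)$ at $(\theta,\theta_0,0)$. By Lemma \ref{sing} and \eqref{ode}, the difference $\kappa\tanh r-\hat\kappa$ and its $\theta$-derivative therefore tend to zero uniformly as $\sigma\to0$.

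We next show that $\partial_\theta\Theta_\sigma(\kappa)>0$ for $\theta$ in a fixed interval $J$ around $\theta_0$, for all $r$ and all small $\sigma$. If $s\le s_0$ with $s_0$ small, then every component of $\partial_\theta\hat\kappa$ is at least $1$ near $\theta_0$, and the assertion follows from ellipticity. If $s\ge s_0$, the vectors $s\kappa^E(\theta_0)$ form a compact subset of $\partial\Gamma_k\cap\Gamma_{k-1}$. Near this set, $\Theta_t\to\Theta_0$ in $C^1$ as $t\to0$, by the implicit function theorem. The assertion then follows from \eqref{T0} and the inequality $3(1-s)+se'(\theta_0)\ge c>0$. Since $\Theta_\sigma(\kappa)=0$ at $\theta=\theta_*(r)\in J$, this proves \eqref{sign} on $J$.

To the right of $J$, Lemma \ref{euclid} gives $\Theta_0(\hat\kappa)\ge c>0$. To the left of $J$, it gives $\Theta_0(\hat\kappa)\le-c$ on $\operatorname{supp}\zeta$, and $\Theta_0(\hat\kappa)\le0$ elsewhere. In each case, \eqref{sign} follows from \eqref{T0} when $\sigma$ is small. The claim is proved.

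Now suppose that a $C^2$ hypersurface $\Sigma=\partial D$ spans $\Omega$ and satisfies \eqref{eq}. At the ideal limit points of $\bH^{n+1}\setminus D$, we have $\cU\le0$. If $\cU$ were positive somewhere on $\bH^{n+1}\setminus D$, it would attain a positive maximum over this set, necessarily at a point of $\Sigma$. There, the second fundamental form of $\Sigma$ would dominate that of the level set of $\cU$. By \eqref{sign} we would get $\Theta_\sigma(\kappa[\Sigma])>0$, which is false. In the same way, $\cU$ cannot be negative on $\overline D$. Therefore $\Sigma=\{\cU=0\}$. But the tangent cone of this set at the origin is $\{\theta=\theta_0\}$, which is not a hyperplane. This contradiction completes the proof. \qed

\end{document}
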